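\documentclass[11pt]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{conj}[equation]{Conjecture}

\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Art}{Art}

\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\calG}{\mathcal G}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Sylvester's problem and products of linear forms}
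\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D(t)$ be a product of any number of linear polynomials over $\Q$, other than a constant times a cube. Under an explicit condition that almost always holds, we prove that $D(t)$ is a sum of two rational cubes for a set of $t \in \Q$ that is dense in $\R$. If $g$ is a binary cubic form whose discriminant is not a square in $\Q(\sqrt{-3})$, we prove with no further condition on $D$ that the surface $g(z,w)=D(t)\neq 0$ satisfies the Hasse principle, and that its rational points are dense when they exist. These surfaces have unbounded geometric genus. The proofs use the recently announced $3$-converse to the theorem of Gross--Zagier and Kolyvagin.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

For a cubefree integer $m \geq 3$, the equation $z^3+w^3=m$ has a rational solution exactly when the corresponding elliptic curve has positive rank. Sylvester's conjecture predicts a solution whenever $m$ is a prime congruent to $4$, $7$ or $8$ modulo $9$. Dasgupta and Voight \cite{DV} proved this with mock Heegner points for the primes in the first two classes modulo which $3$ is not a cube. Yin has since completed these two classes, as Elkies had announced in 1994, and Burungale and Tian have settled the third; see \cite{BT1}. For general integers, Alp\"oge, Bhargava and Shnidman \cite{ABS} showed that a positive proportion are sums of two cubes.

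These results say little about the values of a polynomial $D(t)$, which form a very sparse set when the degree is large. The question is then one about rational points on the elliptic surface $z^3+w^3=D(t)$, and it belongs to a general conjecture.

\begin{conj}[Mazur \cite{Mazur}] \label{conj:mazur}
For an elliptic surface over $\PP^1_\Q$, the set of $t \in \Q$ whose fiber has positive rank is either finite or dense in $\R$.
\end{conj}

There are two traditional ways to find such fibers. One is to produce a section, or a multisection of genus at most one. This is effective on rational and K3 surfaces, but there is no known general source of such curves in Kodaira dimension one. The other is to show that the root number varies, as in \cite{VA, Desjardins}, and this yields points only under the parity conjecture.

\subsection{Main results}

We treat families of cubic twists whose singular fibers lie over rational points. Put $K=\Q(\sqrt{-3})$. A \emph{split form} is a binary form
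\begin{equation} \label{e:D}
D(x,y)=a\prod_{i=1}^r \ell_i(x,y)^{e_i}, \qquad r \geq 2, \quad e_i \in \{1,2\}, \quad 3 \mid e_1+\dots+e_r,
\end{equation}
where $a \in \Q^\times$ and the $\ell_i \in \Z[x,y]$ are primitive, pairwise nonproportional linear forms. A polynomial in $t$ with only rational roots, other than a constant times a cube, gives a split form once we remove cubes and homogenize. If $t \in \PP^1(k)$ is not a root of $D$, then $D(t)$ is well defined in $k^\times/k^{\times 3}$.

Let $\zeta_i \in \Z^2$ be a primitive zero of $\ell_i$. Let $\calG$ be the group of expressions
\[ h=b\prod_{j=1}^r \ell_j^{n_j}, \qquad b \in \Q^\times/\Q^{\times 3}, \quad n_j \in \F_3, \quad n_1+\dots+n_r=0. \]
For $h \in \calG$, the form $\ell_i$ has exponent $0 \in \F_3$ in $hD^{-e_in_i}$. Omitting this factor, we may evaluate:
\begin{equation} \label{e:partial}
\partial_i(h)=(hD^{-e_in_i})(\zeta_i) \in \Q^\times/\Q^{\times 3}.
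\end{equation}
Each $\partial_i$ is a homomorphism. We say that $D$ is \emph{nondegenerate} if $\bigcap_i \ker \partial_i=\la D \ra$. This can be checked by linear algebra over $\F_3$, and it holds for almost all choices of integer roots (Lemma~\ref{l:generic}).

\begin{thm} \label{t:cubes}
Let $D$ be a nondegenerate split form. Then the set of $t \in \PP^1(\Q)$ for which $z^3+w^3=D(t)$ has Mordell--Weil rank and analytic rank one is dense in $\PP^1(\R)$.
\end{thm}

For example, $t(t+1)\cdots(t+8)$ is a sum of two rational cubes for a dense set of rational $t$; see \S\ref{s:examples}.

Next we replace $z^3+w^3$ by a binary cubic form $g$, and write $C_m$ for the plane cubic $g(z,w)=mu^3$. When $g$ is irreducible there is no longer an obvious point, and the curves $C_m$ can violate the Hasse principle. Our second theorem shows that the family as a whole does not.

\begin{thm} \label{t:hasse}
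Let $g \in \Z[z,w]$ be a binary cubic form whose discriminant is not a square in $K$, and let $D$ be any split form. Suppose that for each place $v$ of $\Q$ we are given $t_v \in \PP^1(\Q_v)$, not a root of $D$, with $C_{D(t_v)}(\Q_v) \neq \emptyset$.

Then there exists $t \in \PP^1(\Q)$, as close as we like to $t_v$ at any finite set of places, such that $C_{D(t)}$ has a rational point and is an elliptic curve of Mordell--Weil rank and analytic rank one.
\end{thm}

\begin{cor} \label{c:dense}
Let $X$ be the surface $g(z,w)=D(t,1) \neq 0$. In the setting of Theorem~\textup{\ref{t:hasse}}, or of Theorem~\textup{\ref{t:cubes}} with $g=z^3+w^3$, the set $X(\Q)$ is Zariski dense in $X$ and dense in $X(\R)$.

Moreover, Conjecture~\textup{\ref{conj:mazur}} holds, with a dense set of fibers of positive rank, for
\begin{equation} \label{e:mordell}
Y^2=Z^3+\delta D(t)^2
\end{equation}
whenever $D$ is a split form and $\delta \in \Z$ is not a square in $K$.
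\end{cor}

The surface \eqref{e:mordell} has geometric genus $\frac13\deg D-1$, and it has Kodaira dimension one as soon as $\deg D \geq 9$.

We should be precise about what is assumed. Our own work is to construct fibers whose $3^\infty$-Selmer group is $\Q_3/\Z_3$. The rational points then come from the $3$-converse theorem, stated below as Theorem~\ref{t:converse}. It is announced in the preprint \cite{OpenAI}. Burungale and Tian \cite{BT2} give an exposition that proves several of its steps and quotes the automorphic lower bound. All three results above depend on it.

\subsection{Sketch of the proof}

The Jacobian of $C_m$ has a rational $3$-isogeny whose kernel does not depend on $m$. So the associated Selmer groups all lie in one cohomology group, and only their local conditions move. We first design local conditions that give the Selmer group we want. We then look for $\xi \in \Z^2$ such that $m=D(\xi)$ realizes them. The theorem of Green, Tao and Ziegler lets us do so with one additional prime $p_i$ dividing each $\ell_i(\xi)$. The difficulty is the effect of these $r$ primes.

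Under the hypothesis of Theorem~\ref{t:hasse}, there is a congruence class of primes at which the local cohomology vanishes. Reciprocity would ordinarily prevent us from putting every $p_i$ in this class. We get around this by making $\ell_i(\xi)$ divisible by the cube of an auxiliary prime, which changes the quadratic characters of $p_i$ and leaves the curve unchanged. For this reason no root number condition appears in the theorem.

For $z^3+w^3$ there are no such primes, and the Selmer group depends on the cubic residue symbols of the $p_i$ modulo one another, which we cannot prescribe. However, on a subspace of codimension one the unknown part of these symbols cancels by homogeneity, and only the symbols of the constants \eqref{e:partial} remain. We use Rado's theorem to choose these so that the descent matrix on that subspace is invertible. Global duality then determines the last dimension.

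\subsection{Earlier work and remaining cases}

The plan of shrinking a Selmer group in a pencil until a given torsor must be soluble is due to Swinnerton-Dyer. It was developed with Colliot-Th\'el\`ene and Skorobogatov \cite{CSS}, assuming Schinzel's hypothesis and the finiteness of $\Sha$, and applied to diagonal cubic surfaces in \cite{SD}. Our nondegeneracy condition is the analogue of Condition (D) in \cite{CSS}. Harpaz, Skorobogatov and Wittenberg \cite{HSW} replaced Schinzel's hypothesis by the theorem of Green, Tao and Ziegler in fibration arguments.

Changing one local condition at a time, and twisting by primes with trivial local cohomology, are techniques of Mazur and Rubin \cite{MR}. Descent has been combined with additive patterns of primes by Koymans--Pagano \cite{KP} and Alp\"oge--Bhargava--Ho--Shnidman \cite{ABHS}, and for twists of the Fermat cubic by Wu--Zhu \cite{WZ}. In those arguments the points come from explicit families. Here the family is given in advance and we assume no point of infinite order on it.

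We do not treat polynomials with irrational roots. For $z^3+w^3$ we also leave out the degenerate $D$. Some restriction is natural for a proof by first descent, since an element of $\bigcap_i\ker\partial_i$ survives the local conditions at all the primes that we introduce. Removing the restriction appears to require higher descents.

\subsection{Organization}

In \S\ref{sec:curves} we set up the isogeny descent and give a criterion for rank one. In \S\ref{sec:primes} we construct values of $D$ with controlled factorization. We prove Theorem~\ref{t:hasse} in \S\ref{sec:hasse}, and Theorem~\ref{t:cubes} and Corollary~\ref{c:dense} in \S\ref{sec:cubes}.

\section{The curves $C_m$} \label{sec:curves}

In this section $g \in \Z[z,w]$ is a binary cubic form with discriminant $\Delta \neq 0$. All dimensions are over $\F_3$.

\subsection{Basic facts}

Let $k \supseteq \Q$ be a field, let $m \in k^\times$, and let $E_m$ be the Jacobian of $C_m$. The group $\mu_3$ acts on $C_m$ by scaling $u$, and its fixed locus is the set $T$ of three points with $u=0$. These are collinear flexes, so their differences form a subgroup $M \subset E_m$ of order $3$, namely the subgroup fixed by $\mu_3$. Galois acts on $M$ through the sign of its action on $T$, that is, through the character of $k(\sqrt{\Delta})$.

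The set $T$ is a torsor under $M$. Its class $c \in H^1(\Q,M)$ does not depend on $m$, and its image in $H^1(k,E_m)$ is the class of $C_m$. It is unramified at the primes not dividing $\Delta$.

Let $\phi\colon E_m \to E'_m=E_m/M$ be the quotient. The kernel of the dual isogeny is $M'=\Hom(M,\mu_3)$, on which Galois acts through the character of $k(\sqrt{-3\Delta})$. For a place $v$ and $m \in \Q_v^\times$, let
\[ W_v(m) \subseteq H^1(\Q_v,M) \]
be the image of $E_m'(\Q_v)/\phi E_m(\Q_v)$. It depends only on $m$ modulo cubes, and
\begin{equation} \label{e:soluble}
C_m(\Q_v) \neq \emptyset \quad \Longleftrightarrow \quad c_v \in W_v(m).
\end{equation}
The corresponding subgroup of $H^1(\Q_v,M')$ for the dual isogeny is the annihilator of $W_v(m)$ under local duality.

\begin{lem} \label{l:local}
Let $q \nmid 3\Delta$ be prime, and put $d=\dim M(\Q_q)$ and $d'=\dim M'(\Q_q)$. Then $\dim H^1(\Q_q,M)=d+d'$ and $\dim H^1_\ur(\Q_q,M)=d$. If $3 \mid v_q(m)$, then $W_q(m)=H^1_\ur(\Q_q,M)$. Otherwise $\dim W_q(m)=d'$.
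\end{lem}

\begin{proof}
The first assertions follow from local duality and the local Euler characteristic formula. If $3 \mid v_q(m)$, then $E_m$ has good reduction, so $W_q(m)$ is the unramified subgroup.

Otherwise $E_m$ is a ramified cubic twist of a curve with good reduction, and inertia acts on the $3$-power torsion of $E_m$ and $E_m'$ through the full group $\mu_3$. Hence $E_m(\Q_q)[3^\infty]=M(\Q_q)$ and $E'_m(\Q_q)[3^\infty]=M'(\Q_q)$. As $q \neq 3$, each group of local points is the product of its $3$-power torsion and a uniquely $3$-divisible group. Since $\phi$ kills $M$, we obtain $E'_m(\Q_q)/\phi E_m(\Q_q) \simeq M'(\Q_q)$.
\end{proof}

\subsection{Selmer groups and a criterion for rank one}

Let $W=(W_v)_v$ be any collection of subgroups $W_v \subseteq H^1(\Q_v,M)$, almost all equal to the unramified subgroup. Let $\Sel(W) \subset H^1(\Q,M)$ be the finite group cut out by the $W_v$, and let $\Sel'(W) \subset H^1(\Q,M')$ be the one cut out by their annihilators. The Greenberg--Wiles formula \cite[Theorem 8.7.9]{NSW} states that
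\begin{equation} \label{e:wiles}
\dim \Sel(W)-\dim \Sel'(W)=\dim M(\Q)-\dim M'(\Q)+\sum_v \bigl(\dim W_v-\dim M(\Q_v)\bigr).
\end{equation}
For $m \in \Q^\times$ and $W_v=W_v(m)$ we write $\Sel(m)$ and $\Sel'(m)$. These are the Selmer groups of $\phi$ and its dual.

The following is the only source of rational points in this paper.

\begin{thm}[{\cite[Theorem 1.1]{OpenAI}; see also \cite{BT2}}] \label{t:converse}
Let $E$ be an elliptic curve over $\Q$ whose $3^\infty$-Selmer group has $\Z_3$-corank one. Then $E$ has analytic rank one and Mordell--Weil rank one, and $\Sha(E)$ is finite.
\end{thm}

\begin{prop} \label{p:criterion}
Let $m \in \Q^\times$. Suppose that $E_m(\Q)[3]=0$, that $\Sel'(m)=0$, and that $\dim \Sel(m)=1+\dim M'(\Q)$. Then $E_m$ has Mordell--Weil rank and analytic rank one. If also $c \in \Sel(m)$, then $C_m \simeq E_m$ over $\Q$.
\end{prop}

\begin{proof}
Since $E_m(\Q)[3]=0$, there is an exact sequence
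\[ 0 \to M'(\Q) \to \Sel(m) \to \Sel_3(E_m) \to \Sel'(m), \]
and $\Sel_3(E_m)$ is the $3$-torsion of $\Sel_{3^\infty}(E_m)$. So this $3$-torsion has dimension one. Write $\Sel_{3^\infty}(E_m) \simeq (\Q_3/\Z_3)^s \oplus A$ with $A$ finite. Cassels' pairing \cite{Cassels} is alternating and nondegenerate on $A$, so $\dim A[3]$ is even. Thus $s=1$ and $A=0$.

By Theorem~\ref{t:converse} both ranks are one. Then $E_m(\Q)/3E_m(\Q)$ fills $\Sel_3(E_m)$, so $\Sha(E_m)[3]=0$. If $c \in \Sel(m)$, the class of $C_m$ lies in this group.
\end{proof}

\section{Prime values} \label{sec:primes}

Fix a split form $D$ and a point $t_\infty \in \PP^1(\R)$ that is not a root, represented by $\xi_\infty \in \R^2$. Since $-1$ is a cube, we may change signs and assume that $\ell_i(\xi_\infty)>0$ for all $i$. Let $S$ be a finite set of primes containing $2$, $3$, the primes up to $r$, the primes occurring in $a$, and the primes dividing some $\ell_j(\zeta_i)$ with $i \neq j$.

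For $q \notin S$, we may choose $\xi_q \in \Z_q^2$ with $\xi_q \equiv \zeta_i \pmod q$ such that $\ell_i(\xi_q)$ is any given element of $q\Z_q$. The other $\ell_j(\xi_q)$ are then units. We use this repeatedly.

For a finite set $\Sigma$ of primes, let $\la \Sigma \ra \subset \Q^\times/\Q^{\times 3}$ be the subgroup it generates, and let $K_\Sigma=K(\sqrt[3]{p} : p \in \Sigma)$. Kummer theory identifies $\Gal(K_\Sigma\,|\,K)$ with $\Hom(\la\Sigma\ra,\F_3)$, and complex conjugation acts on this group by $-1$. Consequently $K$ is the maximal subfield of $K_\Sigma$ that is abelian over $\Q$. A prime $p \equiv 1 \pmod 3$ outside $\Sigma$ has a Frobenius class $\{\pm\lambda\}$, and $\ker\lambda$ consists of the elements of $\la\Sigma\ra$ that are cubes modulo $p$.

\subsection{Linear patterns of primes}

We need the following special cases of known results. Part (a) is the theorem of Green, Tao and Ziegler \cite{GT1,GT2,GTZ}. Part (b) is a case of its extension to primes with prescribed Artin symbols, due to Frei and Tinkov\'a \cite{FT}.

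\begin{thm} \label{t:gtz}
Let $\psi_1,\dots,\psi_r\colon \Z^2 \to \Z$ be affine linear maps with pairwise nonproportional linear parts. Suppose that no prime divides every value of $\psi_1\cdots\psi_r$. Let $\Omega \subset \R^2$ be a nonempty open convex cone on which all the linear parts are positive.
\begin{enumerate}
\item[(a)] There are infinitely many $\eta \in \Omega \cap \Z^2$ such that every $\psi_i(\eta)$ is prime.
\item[(b)] Suppose that all values of all $\psi_i$ are $1$ modulo $3$, and let $\lambda_1,\dots,\lambda_r \in \Hom(\la\Sigma\ra,\F_3)$. Then we may require in addition that $\psi_i(\eta)$ have Frobenius class $\{\pm\lambda_i\}$ in $K_\Sigma$.
\end{enumerate}
\end{thm}

There is no further local condition in (b), because congruences restrict a Frobenius class only on the maximal abelian subfield. Part (b) is not used for Theorem~\ref{t:hasse}.

\subsection{Realizing local data}

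\begin{prop} \label{p:realize}
Let $\Sigma \supseteq S$ be a finite set of primes. For $p \in \Sigma$ let $\xi_p \in \Z_p^2$ satisfy $D(\xi_p) \neq 0$, and put
\[ a_i=\prod_{p \in \Sigma} p^{v_p(\ell_i(\xi_p))}. \]
Let $B$ be a compositum of quadratic fields unramified at the primes outside $\Sigma$, and let $\sigma \in \Gal(B\,|\,\Q)$. Then there exists $\xi \in \Z^2$, arbitrarily close to $\xi_p$ for $p \in \Sigma$ and with direction arbitrarily close to that of $\xi_\infty$, such that
\begin{equation} \label{e:factor}
\ell_i(\xi)=a_i\,\rho_i^3\,p_i \qquad (1 \le i \le r).
\end{equation}
Here the $\rho_i$ and $p_i$ are $2r$ distinct primes outside $\Sigma$, and each $p_i$ has Frobenius $\sigma$ in $B$.

If $B=K$ and $\sigma=1$, we may also prescribe the Frobenius class $\{\pm\lambda_i\}$ of each $p_i$ in $K_\Sigma$.
\end{prop}

\begin{proof}
Let $N_0$ be the conductor of $B$, and let $\Art\colon (\Z/N_0\Z)^\times \to \Gal(B\,|\,\Q)$ be the Artin map. The units $\ell_i(\xi_p)/a_i \in \Z_p^\times$, for $p \in \Sigma$, determine a class $u_i \in (\Z/N_0\Z)^\times$. By Dirichlet's theorem, choose distinct primes $\rho_i \notin \Sigma$ with $\Art(\rho_i)=\sigma\Art(u_i)$. Choose $\xi_{\rho_i} \equiv \zeta_i \pmod{\rho_i}$ with $\ell_i(\xi_{\rho_i})=\rho_i^3$, and put $\Sigma'=\Sigma \cup \{\rho_1,\dots,\rho_r\}$.

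Let $N=\prod_{p \in \Sigma'} p^\nu$ with $\nu$ large, and choose $\xi_0 \in \Z^2$ congruent to $\xi_p$ modulo $p^\nu$ for all $p \in \Sigma'$. Define
\[ \psi_i(\eta)=\frac{\ell_i(\xi_0+N\eta)}{a_i\rho_i^3}. \]
These maps have integer coefficients. Their values are prime to $\Sigma'$, and those of $\psi_i$ are congruent to $u_i\rho_i^{-3}$ modulo $N_0$. Since $\Gal(B\,|\,\Q)$ has exponent $2$, the Artin symbol of this class is $\sigma$.

If $p \notin \Sigma'$, then $p>r$, so the $r$ lines $\ell_i=0$ do not cover $\F_p^2$. Hence $p$ does not divide every value of $\psi_1\cdots\psi_r$.

Now apply Theorem~\ref{t:gtz} and put $\xi=\xi_0+N\eta$ with $\eta$ large. We take for $\Omega$ a narrow cone near $\xi_\infty$ whose closure avoids the finitely many directions in which two of the forms $\ell_i/(a_i\rho_i^3)$ agree. The primes $p_i=\psi_i(\eta)$ are then distinct. When $B=K$ and $\sigma=1$, all values of the $\psi_i$ are $1$ modulo $3$, so part (b) applies.
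\end{proof}

\section{The Hasse principle} \label{sec:hasse}

In this section we prove Theorem~\ref{t:hasse}. By hypothesis $B=\Q(\sqrt{\Delta},\sqrt{-3\Delta})$ has degree $4$. In particular $M(\Q)=M'(\Q)=0$, and so $E_m(\Q)[3]=0$ for all $m$.

\subsection{Three kinds of primes}

Say that a prime $q \nmid 6\Delta$ has \emph{type} $(\epsilon,\epsilon')$ if its Frobenius acts by the sign $\epsilon$ on $M$ and by $\epsilon'$ on $M'$. Lemma~\ref{l:local} gives the following dimensions.
\begin{equation} \label{e:types}
\begin{array}{c|ccc}
\text{type} & H^1(\Q_q,M) & H^1_\ur(\Q_q,M) & W_q(m) \text{ when } 3 \nmid v_q(m) \\
\hline
(+,-) & 1 & 1 & 0 \\
(-,+) & 1 & 0 & 1 \\
(-,-) & 0 & 0 & 0
\end{array}
\end{equation}
Thus twisting by a prime of the first type adds a condition on $\Sel$ and removes one on $\Sel'$. The second type does the reverse, and the third has no local effect.

\begin{lem} \label{l:cheb}
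Let $V \subset H^1(\Q,M)$ be a finite subgroup and $V_0 \subset V$ a subgroup of index $3$. There are infinitely many primes $q$ of type $(+,-)$ such that the kernel of $V \to H^1(\Q_q,M)$ is $V_0$. The same holds for $M'$ and the type $(-,+)$.
\end{lem}

\begin{proof}
Since $[B:\Q]$ is prime to $3$, restriction embeds $V$ in $\Hom(G_B,M)$. As $\dim M=1$, the evaluation map $G_B \to \Hom(V,M)$ is therefore surjective.

Let $\gamma \in G_\Q$ act trivially on $M$ and nontrivially on $M'$. Coboundaries vanish at $\gamma$, so evaluation at $\gamma$ is a linear map $V \to M$. After multiplying $\gamma$ by an element of $G_B$, we may assume that its kernel is $V_0$. By Chebotarev's theorem, infinitely many primes have Frobenius conjugate to $\gamma$ in the finite Galois extension of $\Q$ cut out by $B$ and $V$. These primes have the required property. The argument for $M'$ is the same.
\end{proof}

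\subsection{Choosing the local conditions}

Enlarge $S$ to contain the primes dividing $\Delta$ and the primes at which we wish to approximate. For $p \in S$, let $\xi_p \in \Z_p^2$ represent $t_p$.

Let $P$ and $P'$ be finite sets of primes outside $S$, of types $(+,-)$ and $(-,+)$ respectively. Define local conditions $W=W(P,P')$ by
\[ W_p=\begin{cases}
W_p(D(\xi_p)), & \text{if } p \in S; \\
0, & \text{if } p \in P; \\
H^1(\Q_p,M), & \text{if } p \in P'; \\
H^1_\ur(\Q_p,M), & \text{otherwise.}
\end{cases} \]
At the real place the cohomology vanishes. At this stage we do not ask that $W$ come from an elliptic curve.

\begin{prop} \label{p:design}
We can choose $P$ and $P'$ so that $\Sel'(W)=0$, $\dim\Sel(W)=1$ and $c \in \Sel(W)$.
\end{prop}

\begin{proof}
Start with $P=P'=\emptyset$. Then $c \in \Sel(W)$, by \eqref{e:soluble} and because $c$ is unramified outside $S$. By \eqref{e:wiles} and \eqref{e:types}, the difference $\dim\Sel(W)-\dim\Sel'(W)$ falls by one when a prime is added to $P$, and rises by one when a prime is added to $P'$.

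If $\Sel(W) \neq \la c \ra$, choose a subgroup $V_0$ of index $3$ containing $c$, and add to $P$ a new prime given by Lemma~\ref{l:cheb}. This replaces $\Sel(W)$ by $V_0$, and so it leaves $\dim\Sel'(W)$ unchanged. Repeating, we reach $\Sel(W)=\la c \ra$.

In the same way, we add primes to $P'$ that lower $\dim \Sel'(W)$ by one at a time. At each such step $\Sel(W)$ can only grow, and its dimension is unchanged, so it stays equal to $\la c \ra$. We reach $\Sel'(W)=0$.

If $c \neq 0$ we are done. If $c=0$, add any further prime to $P'$. Then $\Sel'(W)$ remains zero and $\dim\Sel(W)$ becomes one.
\end{proof}

\subsection{Proof of Theorem~\ref{t:hasse}}

Take $P$ and $P'$ from Proposition~\ref{p:design}. For $q \in P \cup P'$, choose $\xi_q \equiv \zeta_1 \pmod q$ with $\ell_1(\xi_q)=q$. Apply Proposition~\ref{p:realize} with $\Sigma=S \cup P \cup P'$, with the field $B$, and with $\sigma$ of type $(-,-)$. Put $m=D(\xi)$.

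We claim that $W_p(m)=W_p$ for every prime $p$. For $p \in S$, the quotient $m/D(\xi_p)$ is a cube in $\Q_p$ once the approximation is close enough. For $p \in P \cup P'$ we have $v_p(m)=e_1$, and \eqref{e:types} applies. For $p=p_i$ the group $H^1(\Q_p,M)$ is zero. At every other prime, including the $\rho_i$, we have $3 \mid v_p(m)$ by \eqref{e:factor}, so $W_p(m)$ is the unramified subgroup.

Hence $\Sel(m)=\Sel(W)$ and $\Sel'(m)=\Sel'(W)$. By Proposition~\ref{p:criterion}, the image $t$ of $\xi$ in $\PP^1(\Q)$ has the required properties. \qed

\section{Sums of two cubes} \label{sec:cubes}

We now take $g=z^3+w^3$ and prove Theorem~\ref{t:cubes}. Here $C_m \simeq E_m$, $M \simeq \mu_3$ and $M' \simeq \Z/3\Z$.

\subsection{The descent}

We identify $H^1(k,M)$ with $k^\times/k^{\times 3}$. In Selmer's description \cite{Selmer}, a class $b$ lies in $W_v(m)$ if and only if the curve
\begin{equation} \label{e:torsor}
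bz^3+b^{-1}w^3=mu^3
\end{equation}
has a point over $\Q_v$. In particular $m \in W_v(m)$.

\begin{lem} \label{l:six}
Suppose that $m$ is, up to cubes, $6$ times a product of primes congruent to $1$ modulo $3$. Then:
\begin{enumerate}
\item[(a)] $W_p(m)=\la m \ra$ for each prime $p \equiv 1 \pmod 3$ with $3 \nmid v_p(m)$;
\item[(b)] if $\dim\Sel(m) \le 2$, then $E_m$ has Mordell--Weil rank and analytic rank one.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{l:local}, $\dim W_p(m)=1$ for every $p \neq 3$ with $3 \nmid v_p(m)$. This gives (a).

As $z$ runs through $1+3\Z_3$, the value $2z^3+4$ runs through $6+9\Z_3$. This set meets every class of valuation $1$ in $\Q_3^\times/\Q_3^{\times3}$. Taking $w=2$ in \eqref{e:torsor}, we see that $2 \in W_3(m)$. So $W_3(m)=\la 2,m \ra$ has dimension $2$.

In \eqref{e:wiles}, the global terms contribute $-1$, the prime $3$ contributes $2$, the prime $2$ contributes $1$, and all other places contribute $0$. Thus $\dim\Sel(m)-\dim\Sel'(m)=2$. If $\dim\Sel(m) \le 2$, then $\dim \Sel(m)=2$ and $\Sel'(m)=0$. Finally, $E_m(\Q)$ is torsion-free because the cubefree part of $m$ exceeds $2$; see \cite[\S 1.1]{DV}. So Proposition~\ref{p:criterion} applies.
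\end{proof}

\subsection{Choosing the residue symbols} \label{s:rado}

Near $\zeta_1$ in $\Z_p^2$, the forms $\ell_2,\dots,\ell_r$ are constant modulo cubes, while $\ell_1$ takes every small value. So $D$ takes every class in $\Q_p^\times/\Q_p^{\times 3}$. For $p \in S$, choose $\xi_p \in \Z_p^2$ with
\begin{equation} \label{e:valS}
v_p(D(\xi_p)) \equiv \begin{cases} 1 \pmod 3, & \text{if } p=2,3; \\ 0 \pmod 3, & \text{otherwise.} \end{cases}
\end{equation}

We will use a set $Q=\{q_{ik} : 1 \le i,k \le r\}$ of $r^2$ distinct primes outside $S$, where $q_{ik}$ is to divide $\ell_i(\xi)$ exactly once. The linear algebra in this subsection is the same for every choice of these primes, so for now we treat them as symbols. Put $\Sigma=S \cup Q$ and
\[ a_i=\prod_{p \in S} p^{v_p(\ell_i(\xi_p))}\prod_{k=1}^r q_{ik}. \]
Consider the subgroup
\[ U=\Bigl\{ b\prod_{j=1}^r (\ell_j/a_j)^{n_j} \;:\; b \in \la \{2,3\} \cup Q \ra, \ \ n_1+\dots+n_r=0 \Bigr\} \subset \calG. \]
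By \eqref{e:valS} we have $D \in U$. The quotient $\overline U=U/\la D \ra$ has dimension
\[ (r^2+2)+(r-1)-1=r(r+1). \]
By the choice of $S$, the maps \eqref{e:partial} induce linear maps $\partial_i\colon \overline U \to \la\Sigma\ra$.

\begin{lem} \label{l:rado}
There are linear maps $\lambda_{ik}\colon \la\Sigma\ra \to \F_3$, for $1 \le i \le r$ and $0 \le k \le r$, such that the $r(r+1)$ maps $\lambda_{ik} \circ \partial_i$ form a basis of the dual of $\overline U$.
\end{lem}

\begin{proof}
Rado's theorem \cite{Rado} says that one can choose linearly independent vectors, one from each member of a finite family of subspaces, provided that every $j$ members of the family span a space of dimension at least $j$.

Let $V_i$ be the space of functionals on $\overline U$ that factor through $\partial_i$. We apply the theorem to the family in which each $V_i$ is repeated $r+1$ times. It suffices to show that
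\[ \dim \sum_{i \in I} V_i \geq (r+1)\,\#I \]
for every nonempty $I \subseteq \{1,\dots,r\}$. If $I$ is the whole set, then the sum is the whole dual space because $D$ is nondegenerate, and equality holds. Otherwise, note that $\partial_i(b)=b$ for a constant $b$, so already a single $V_i$ has dimension at least $r^2+2>(r+1)(r-1)$.
\end{proof}

For $q=q_{ik}$ we write $\lambda_q=\lambda_{ik}$. We now replace the symbols by primes.

\begin{lem} \label{l:aux}
We can choose the primes $q \in Q$, all congruent to $1$ modulo $3$, and points $\xi_q \in \Z_q^2$, such that for $q=q_{ik}$:
\begin{enumerate}
\item[(a)] $\xi_q \equiv \zeta_i \pmod q$ and $v_q(\ell_i(\xi_q))=1$;
\item[(b)] an element $b \in \la\Sigma\ra$ lies in $\la D(\xi_q) \ra \subset \Q_q^\times/\Q_q^{\times 3}$ if and only if $\lambda_q(b)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
We choose the primes one at a time. With each we choose a surjection $\chi_q\colon \Z_q^\times \to \F_3$, and we arrange that $\chi_q(b)=\lambda_q(b)$ for all $b \in \Sigma \smallsetminus \{q\}$.

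Suppose that the primes in $Q_0 \subset Q$ have been chosen. We impose two conditions on the next prime $q$. The first is that $\chi_{q'}(q)=\lambda_{q'}(q)$ for $q' \in Q_0$, where the right side is the value already assigned to the symbol $q$. This is a congruence condition modulo the primes in $Q_0$. The second is that $q \equiv 1 \pmod 3$ and that its Frobenius class in $K_{S \cup Q_0}$ be the restriction of $\{\pm\lambda_q\}$.

The maximal abelian subfield of $K_{S \cup Q_0}$ is $K$, so the two conditions are compatible, and Chebotarev's theorem provides $q$. By the second condition, one of the two surjections $\Z_q^\times \to \F_3$ agrees with $\lambda_q$ on $S \cup Q_0$, and we take it as $\chi_q$.

Once all the primes are chosen, extend $\chi_q$ to $\Q_q^\times$ by $\chi_q(q)=\lambda_q(q)$. Then $\chi_q$ agrees with $\lambda_q$ on $\la\Sigma\ra$, and its kernel is a line in the two-dimensional space $\Q_q^\times/\Q_q^{\times 3}$. Take $\xi_q \equiv \zeta_i \pmod q$ with $\ell_i(\xi_q)=q\varepsilon$ for a unit $\varepsilon$. Then $\chi_q(D(\xi_q))$ is a constant plus $e_i\chi_q(\varepsilon)$, and we choose $\varepsilon$ to make it zero. The class $D(\xi_q)$ has valuation $e_i$, so it is nontrivial and generates the kernel.
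\end{proof}

\subsection{Proof of Theorem~\ref{t:cubes}}

Apply Proposition~\ref{p:realize} with $B=K$ and $\sigma=1$, requiring $p_i$ to have Frobenius class $\{\pm\lambda_{i0}\}$ in $K_\Sigma$. Put $m=D(\xi)$, where $\xi$ is close enough to the $\xi_p$ that $\xi \equiv \xi_p \pmod p$ and $m/D(\xi_p)$ is a cube in $\Q_p$ for all $p \in \Sigma$. By \eqref{e:factor} and \eqref{e:valS},
\[ m = 6\prod_{i=1}^r (p_i\,q_{i1}\cdots q_{ir})^{e_i} \quad \text{in } \Q^\times/\Q^{\times 3}. \]
By Lemma~\ref{l:six}(b), it is enough to show that $\dim\Sel(m) \le 2$.

By Lemma~\ref{l:local}, $\Sel(m)$ lies in the group generated by $2$, $3$, the primes of $Q$, and $p_1,\dots,p_r$. Let $\Sel_0 \subseteq \Sel(m)$ be the subgroup on which the exponents of the $p_j$ sum to zero. It has codimension at most one. Since $\ell_j(\xi)/a_j$ equals $p_j$ modulo cubes, every element of $\Sel_0$ has the form $h(\xi)$ with $h \in U$. Let $n_j$ be the exponent of $\ell_j$ in such an $h$.

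Fix $i$, and let $\pi$ be one of the primes $p_i,q_{i1},\dots,q_{ir}$. Then $\pi$ divides $\ell_i(\xi)$ and no other $\ell_j(\xi)$, so $\xi$ is a unit multiple of $\zeta_i$ modulo $\pi$. The expression $hD^{-e_in_i}$ does not involve $\ell_i$, and its degree is divisible by $3$. Hence the unknown unit contributes only a cube, and
\begin{equation} \label{e:key}
h(\xi)\,m^{-e_in_i}=\partial_i(h) \quad \text{in } \Q_\pi^\times/\Q_\pi^{\times 3}.
\end{equation}
By Lemma~\ref{l:six}(a), $h(\xi)$ lies in $\la m \ra$ locally at $\pi$. By \eqref{e:key}, so does $\partial_i(h)$.

For $\pi=q_{ik}$, this gives $\lambda_{ik}(\partial_i(h))=0$ by Lemma~\ref{l:aux}(b). For $\pi=p_i$, the element $\partial_i(h)$ is a unit and $3 \nmid v_\pi(m)$. So $\partial_i(h)$ is a cube modulo $p_i$, which says that $\lambda_{i0}(\partial_i(h))=0$.

Lemma~\ref{l:rado} now shows that $h \in \la D \ra$. Thus $\Sel_0=\la m \ra$ and $\dim \Sel(m) \le 2$. The image of $\xi$ in $\PP^1(\Q)$ can be taken arbitrarily close to $t_\infty$, and $t_\infty$ was any real point other than a root of $D$. This proves the theorem. \qed

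\begin{proof}[Proof of Corollary~\textup{\ref{c:dense}}]
A real number has a unique real cube root, so $(z:w:u) \mapsto (z:w)$ is a homeomorphism $C_m(\R) \to \PP^1(\R)$. Thus $C_m(\R)$ is a circle. If $C_m$ is an elliptic curve of positive rank, its rational points form an infinite subgroup of this circle and are dense in it.

In either setting, such fibers lie over a dense set of real $t$. (In Theorem~\ref{t:hasse} we may take $t_\infty$ freely, since every real fiber has points.) The map $X(\R) \to \R$ is a submersion, so $X(\Q)$ is dense in $X(\R)$. Infinitely many fibers have infinitely many rational points, so $X(\Q)$ is also Zariski dense.

For the last assertion take $g=w(z^2-\delta w^2)$, which has discriminant $4\delta$. Every $C_m$ contains $(1:0:0)$, so the local hypothesis of Theorem~\ref{t:hasse} is automatic. The substitution $Y=mz/w$, $Z=mu/w$ takes $C_m$ to $Y^2=Z^3+\delta m^2$.
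\end{proof}

\subsection{Examples} \label{s:examples}

If $r=2$, every element of $\calG$ is a constant times a power of $D$, so $D$ is nondegenerate. For larger $r$ there is a simple sufficient condition.

\begin{lem} \label{l:generic}
Let $r \geq 3$. Suppose that for each $j \geq 2$ there is a prime $p$ that divides $\ell_j(\zeta_1)$ exactly once, does not occur in $a$, and divides no $\ell_k(\zeta_i)$ with $i \neq k$ and $\{i,k\} \neq \{1,j\}$. Then $D$ is nondegenerate.

In particular, for fixed $a$ and $e_1,\dots,e_r$, the form $a\prod_i (x-\alpha_iy)^{e_i}$ is nondegenerate for a set of $(\alpha_1,\dots,\alpha_r) \in \Z^r$ of density one.
\end{lem}

\begin{proof}
Let $h=b\prod_j\ell_j^{n_j}$ be killed by all $\partial_i$. Multiplying by a power of $D$, we may assume that $n_1=0$. Fix $j \geq 2$ and take the corresponding prime $p$. For $k \notin \{1,j\}$, the valuation of $\partial_k(h)$ at $p$ is $v_p(b)$, so $v_p(b)=0$ in $\F_3$. The valuation of $\partial_1(h)$ is then $n_j$, so $n_j=0$. Hence $h=b=\partial_1(h)=1$.

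For the last statement, fix $j$. Whether a given prime $p$ is suitable depends only on the $\alpha_i$ modulo $p^2$, and for large $p$ the proportion of suitable residues is at least $1/(2p)$. These conditions are independent for distinct $p$, and $\sum_p 1/p$ diverges. So the tuples with no suitable prime have density zero.
\end{proof}

Finally, let $D=x(x+y)\cdots(x+8y)$, with the factors numbered from $0$ to $8$. Then
\[ \partial_i(h)=b\prod_{j \neq i}(j-i)^{n_j-n_i}. \]
Suppose that all of these are cubes.
\begin{itemize}
\item The valuation at $7$ gives $v_7(b)=0$ from $i=2$, and then $n_0=n_7$ and $n_1=n_8$.
\item The valuation at $5$ gives $v_5(b)=0$ from $i=4$, and then $n_i=n_{i+5}$ for $0 \le i \le 3$.
\end{itemize}
Hence $(n_0,\dots,n_8)=(\alpha,\beta,\alpha,\beta,\gamma,\alpha,\beta,\alpha,\beta)$, and the condition on the degree is $\alpha+\beta+\gamma=0$. The valuations at $3$ of $\partial_1(h)$ and $\partial_0(h)$ are $v_3(b)+\alpha+\beta+\gamma$ and $v_3(b)+\alpha+2\beta$. It follows that $\alpha=\beta=\gamma$. So $h=bD^\alpha$, and $b=\partial_0(h)=1$.

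Thus $D$ is nondegenerate, and rational points are dense on
\[ z^3+w^3=t(t+1)(t+2)\cdots(t+8), \]
a surface of Kodaira dimension one and geometric genus two.

\end{document}
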